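\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Int}{int}

\begin{document}

\begin{abstract}
We prove that every closed flat quaternionic contact manifold, and every closed octonionic contact manifold, has an injective developing map and is the quotient of the whole domain of discontinuity of a geometrically finite group. No hypothesis on the Yamabe invariant or on the holonomy is needed, in contrast with conformal and CR geometry, where the statement is false. This solves the global equivalence problem for these manifolds: the conjugacy class of the holonomy group is a complete invariant, and we determine which groups occur.
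\end{abstract}

\title[On the global equivalence of flat contact structures]{On the global equivalence of flat quaternionic and octonionic contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

The spheres at infinity of the hyperbolic spaces over $\K=\R,\mathbb C,\mathbb H,\mathbb O$ are the homogeneous models $G/P$ of four parabolic geometries: the conformal, the CR, the quaternionic contact (qc) and the octonionic contact geometry. The Lie algebras of the isometry groups $G$ are
$$
\mathfrak{so}(n+1,1),\qquad \mathfrak{su}(n+1,1),\qquad \mathfrak{sp}(n+1,1),\qquad \mathfrak f_{4(-20)}.
$$
The last two geometries were introduced by Biquard \cite{Biq1} in order to describe boundaries at infinity of Einstein metrics.

The local equivalence problem is well understood. In the qc case, Minchev and Slov\'ak \cite{MS} constructed the normal Cartan connection explicitly and computed all of its curvature. The curvature is governed by a single tensor, found earlier by Ivanov and Vassilev \cite{IV}, which vanishes exactly when the structure is \emph{flat}, that is, locally equivalent to the sphere. Octonionic contact structures are always flat \cite{Yam,Biq1}.

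Differential invariants cannot distinguish two flat manifolds. What remains is a global problem: to describe all closed flat manifolds $M$, to decide when two of them are equivalent, and to decide whether they really are boundaries at infinity of complete spaces. The available data are the holonomy $\rho:\pi_1(M)\to G$ and the developing map $\dev:\tilde M\to G/P$. The simplest examples are the Kleinian ones, the quotients of domains in the sphere by discrete subgroups of $G$.

Let us first recall what happens in the two classical cases. The product of a closed hyperbolic manifold with a circle is conformally flat, and its holonomy is not discrete if the length of the circle is an irrational multiple of $\pi$. The compact CR quotients of $S^{2n+1}\setminus S^{2n-1}$, see \cite{BS}, have developing maps which are not injective. Uniformization theorems therefore need additional hypotheses. Kuiper \cite{Kui} assumes that $M$ is simply connected. Schoen and Yau \cite{SY}, and Cheng, Chiu and Yang \cite{CCY} in the CR case, impose a sign on the scalar curvature.

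The work on the other two geometries has followed the same pattern. Kamishima \cite{Kam} proved rigidity theorems under assumptions on the fundamental group. If the developing map is not surjective, then it is a covering onto its image; see \cite{Ale} for a proof in all four geometries. Shi and Wang \cite{SW1,SW2} studied connected sums and the quotients by convex cocompact groups, and in \cite{SW1} they posed the uniformization problem for flat qc manifolds of positive scalar curvature.

Our aim is to show that over $\mathbb H$ and $\mathbb O$ no hypothesis is needed. \emph{If $M$ is a closed flat qc manifold of dimension at least seven, or any closed octonionic contact manifold, then $\rho$ is an isomorphism onto a geometrically finite discrete group $\Gamma$, and $\dev$ is a diffeomorphism onto the entire domain of discontinuity of $\Gamma$.} Thus $M$ is the boundary at infinity of a complete hyperbolic orbifold, and it is determined by the conjugacy class of $\Gamma$. The groups that occur are exactly the geometrically finite ones which act freely on a non-empty domain of discontinuity and whose cusps have maximal rank. Orbifold points and cusps cannot be excluded, as finite quotients of the sphere and Heisenberg nilmanifolds show. The theorem covers in particular the manifolds of negative scalar curvature, to which the Green function method of \cite{SY} does not apply. We consider only definite signature, and we make no claim about fillings of curved qc structures, for which we refer to \cite{Biq1,Biq2}.

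The proof constructs the filling by analytic continuation. The manifold $M$ bounds a collar which is locally isometric to the hyperbolic space. We show that this collar carries many pluriharmonic functions, in the sense associated with the operators of Baston and Alesker \cite{Bas,Al1,Al2}, and continue all of them as far as they go. The result is an incomplete, possibly many-sheeted, domain over the hyperbolic space. We then prove that the set of points within distance $t$ of its boundary has capacity $O(t^{k-2})$, where $k=\dim_\R\K$. This is the behaviour of a set of codimension $k\ge4$, which is too small to support any branching. The estimate rests on the positivity of the constant $k(k-2)$, and this is the point at which the complex case differs.

Several of the tools are adapted from complex analysis. The pluriharmonic functions are obtained by the bumping method of Grauert and Andreotti \cite{Gra,AG}, combined with a dimension count on the universal covering as in Gromov, Henkin and Shubin \cite{GHS}. The continuation imitates the envelope of holomorphy. The divergence identity which we use is a form of the Bochner formula of Corlette \cite{Cor2} and of Mok, Siu and Yeung \cite{MSY}; for its consequences on complete manifolds see \cite{KLZ}. Once the group is known to be discrete, geometric finiteness comes from Corlette's spectral gap \cite{Cor1}; a complex analogue of this last step is the theorem of Burns proved in \cite{NR}.

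The text is organized as follows. Section~\ref{sec:prelim} introduces the pluriharmonic functions and the collar. Proposition~\ref{singular} provides functions with prescribed singularities, and Proposition~\ref{capacity} is the capacity estimate. The main result is Theorem~\ref{main}. It is followed by two topological consequences: domains of discontinuity of convex cocompact groups are simply connected, and the only aspherical closed flat manifolds are the Heisenberg infra-nilmanifolds. The appendix states the results on systems with constant coefficients and on discrete groups which we quote, and proves a smoothing lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions concerning the hyperbolic spaces}\label{conv}

From now on $\K$ is $\mathbb H$ or $\mathbb O$, and $n\ge1$, with $n=1$ if $\K=\mathbb O$. We put
$$
k=\dim_\R\K,\qquad m=k(n+1),\qquad \kappa=k(k-2).
$$
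Points of $\K^{n+1}=\R^m$ are written $q=(q_0,q')\in\K\times\K^n$, and $x_1=\operatorname{Re}q_0,x_2,\dots,x_m$ are the real coordinates. A \emph{line} is an affine $\K$-line. For $\K=\mathbb O$ these are the sets $\{q'=aq_0+b\}$ and $\{q_0=c\}$. On a line, each of the projections $q\mapsto q_0$ and $q\mapsto q'$ is either constant or a similarity onto a line.

Let $S=\{|q|<1\}$ be the ball model of the hyperbolic space, with the metric $g$ of sectional curvature in $[-4,-1]$. Its isometry group $G$ is $PSp(n+1,1)$ or $F_{4(-20)}$. We use the following standard facts, see \cite[\S19]{Mos} and \cite[Chapter 1]{Sal}.

(a) The group $G$ acts smoothly on $\bar S$ and transitively on the unit tangent bundle of $S$, and the stabilizer of $0$ acts linearly. The intersections of the lines with $S$ are permuted by $G$. They are totally geodesic, and the metric induced on each of these $k$-dimensional balls is its Poincar\'e metric of curvature $-4$.

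(b) A unit vector $\xi$ is tangent to exactly one line. We write $L_\xi$ for the tangent space of this line and $p_\xi$ for the orthogonal projection onto $L_\xi$. The complement $H_\xi=L_\xi^\perp$ is an orthogonal sum of $n$ spaces of the form $L_\eta$. The restriction of $p_\xi$ to any $L_\eta$ is conformal or zero, so $\tr(p_\xi p_\eta)=k|p_\xi\eta|^2$ for unit $\eta$. The plane spanned by an orthonormal pair $\xi,\eta$ has curvature $-1-3|p_\xi\eta|^2$.

(c) The hyperplane $\Pi=S\cap\{q_0=0\}$ is totally geodesic. The point of $\Pi$ nearest to $q$ is $(0,q')$, and $h=\dist(\cdot,\Pi)$ satisfies $\sinh^2h=|q_0|^2/(1-|q|^2)$.

A \emph{domain over $S$} is a connected Hausdorff manifold $X$ with a local diffeomorphism $D:X\to S$, equipped with the pulled back metric. Two continuous sections of $D$ over a connected set coincide if they agree at one point. For $x\in X$ let $R_X(x)\in(0,\infty]$ be the radius of the largest open metric ball about $Dx$ over which $D$ has a section $\sigma_x$ with $\sigma_x(Dx)=x$. The image of $\sigma_x$ is the metric ball about $x$ of the same radius. The function $R_X$ is $1$-Lipschitz or identically infinite. A \emph{chart centred at $x$} is an isometry of a neighbourhood of $x$ onto an open subset of $S$ which takes $x$ to $0$.

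If a group acts, a \emph{cocompact} set is the union of the translates of a compact set. The symbols $\nabla$, $\Delta=\tr\nabla^2$ and $\dist$ always refer to $g$. We write $\Delta_L$ for the Euclidean Laplacian in the directions of a line $L$. The full Euclidean Laplacian $\Delta_0$ is a sum of $n+1$ such operators.

\subsection{Pluriharmonic functions}

Let $\mathrm{Rm}$ be the curvature tensor of $S$, with $\mathrm{Rm}(\eta,\xi,\xi,\eta)$ the sectional curvature of an orthonormal pair, and put
$$
Q(X,Y,Z,W)=\tfrac13\mathrm{Rm}(X,Y,Z,W)+\tfrac43\big(g(X,W)g(Y,Z)-g(X,Z)g(Y,W)\big).
$$
This tensor is parallel and has the symmetries of a curvature tensor. By (b), $Q(X,\xi,\xi,X)=|X|^2-|p_\xi X|^2$ for unit $\xi$. To a function $u$ we attach the symmetric two-tensors
$$
T_u=\sum_{i,j}\nabla^2u(e_i,e_j)\,Q(e_i,\cdot,\cdot,e_j)+n\kappa u\,g,\qquad
\cP u=\big(\Delta u+(n+1)\kappa u\big)g-T_u,
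$$
where $e_i$ is an orthonormal frame. For a unit vector $\xi$,
\begin{equation}\label{traces}
T_u(\xi,\xi)=\tr_{H_\xi}\nabla^2u+n\kappa u,\qquad \cP u(\xi,\xi)=\tr_{L_\xi}\nabla^2u+\kappa u .
\end{equation}
Thus $T_u(\xi,\xi)$ is a sum of $n$ values of $\cP u$, and $\Delta u+(n+1)\kappa u$ is a sum of $n+1$ of them.

A real or complex function $u$ is \emph{pluriharmonic} if $\cP u=0$. Such functions are eigenfunctions of $\Delta$, hence real analytic. A continuous real function $w$ is \emph{plurisubharmonic} if $\cP\varphi(x)\ge0$ whenever $\varphi$ is smooth, $\varphi\ge w$ near $x$ and $\varphi(x)=w(x)$. For smooth $w$ this means $\cP w\ge0$. Note that $\cP1=\kappa g$ is positive definite.

\begin{lemma}\label{flatform}
Let $f_0=(1-|q|^2)^{(k-2)/2}$. For a unit vector $\xi$ tangent to a line $L$,
$$
\cP(f_0F)(\xi,\xi)=c(\xi)\,\Delta_LF,\qquad c(\xi)>0 .
$$
In particular, $f_0F$ is pluriharmonic if $F$ is affine, and $\sinh^{2-k}h=f_0|q_0|^{2-k}$ is pluriharmonic on $S\setminus\Pi$.
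\end{lemma}

\begin{proof}
By (a) and \eqref{traces}, the left-hand side is the conformal Laplacian of $L\cap S$ applied to $f_0F$. The metric of $L\cap S$ is a constant multiple of $(1-|q|^2)^{-2}|dq|^2$, so the formula is the conformal covariance of that operator. The function $|q_0|^{2-k}$ is harmonic on every line, away from $\Pi$.
\end{proof}

\begin{lemma}\label{bochner}
For every smooth real function $u$ we have $\Div T_u=0$ and
\begin{equation}\label{divineq}
\Div(T_u\nabla u)\le(\Delta u)^2+n\kappa\,u\Delta u .
\end{equation}
\end{lemma}

\begin{proof}
Since $Q$ is parallel and skew in its first two arguments, third derivatives of $u$ enter $\Div T_u$ only through commutators. By the Ricci identity, the value of $\Div T_u$ at a point is a linear function of $du$ at that point. It vanishes if $u$ is pluriharmonic, because then $T_u=0$. By Lemma~\ref{flatform}, every covector is the differential of a pluriharmonic function. Hence $\Div T_u=0$ for all $u$.

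Let $e_i$ be an orthonormal eigenbasis of $\nabla^2u$ with eigenvalues $\lambda_i$. By (b),
\begin{align*}
\Div(T_u\nabla u)=\langle T_u,\nabla^2u\rangle&=\sum_{i,j}\lambda_i\lambda_j\big(1-|p_{e_i}e_j|^2\big)+n\kappa\,u\Delta u\\
&=(\Delta u)^2-\frac1k\Big|\sum_i\lambda_ip_{e_i}\Big|^2+n\kappa\,u\Delta u.\qedhere
\end{align*}
\end{proof}

\subsection{Flat manifolds and their collars}

A qc structure on a manifold of dimension $4n+3$, or an octonionic contact structure on a manifold of dimension $15$, is a distribution whose symbol algebra at each point is the Heisenberg algebra $\K^n\oplus\operatorname{Im}\K$. By a \emph{flat manifold} we mean a connected manifold with such a structure which is locally equivalent to the standard one on $\partial S$. Equivalences between connected open subsets of $\partial S$ are restrictions of elements of $G$, see \cite{CS,Yam}. Hence a flat manifold $M$ has a holonomy homomorphism $\rho:\pi_1(M)\to G$ and a $\rho$-equivariant local equivalence $\dev:\tilde M\to\partial S$, and this pair is unique up to the action of $G$.

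We fix a closed flat manifold $M$ and write $\Gamma=\pi_1(M)$.

\begin{lemma}\label{collar}
For some $r_0>0$, the map $\dev$ on $\tilde M\times\{\infty\}$ extends to an equivariant local diffeomorphism of manifolds with boundary $D:\tilde M\times(r_0,\infty]\to\bar S$, with $1/r$ as the boundary coordinate. On the domain $\tilde N=\tilde M\times(r_0,\infty)$ over $S$, the second coordinate $r$ satisfies $\nabla^2r>0$ and $|\nabla\log r|\le3$.
\end{lemma}

\begin{proof}
The developing map is a section of the bundle $(\tilde M\times\bar S)/\Gamma\to M$ with values in the boundary. Choose a vertical vector field which points inwards along the boundary, and let the section flow for time $1/r$. Since $M$ is compact, this defines a local diffeomorphism $D$ for large $r$.

Near a boundary point, $r=e^\phi\cosh^2d_0$, where $d_0=\dist(0,\cdot)$, $\cosh^2d_0=(1-|q|^2)^{-1}$ and $\phi$ is smooth up to $\partial S$. The Hessian comparison theorem gives $\nabla^2\cosh^2d_0\ge2\cosh^2d_0\,g$, and $|\nabla\cosh^2d_0|\le2\cosh^2d_0$. So it suffices to show that $|\nabla\phi|$ and $|\nabla^2\phi|$ tend to zero at $\partial S$, and by the chain rule we may take $\phi=x_i$. The functions $f_0$ and $f_0x_i$ are eigenfunctions with the same eigenvalue, so $\Delta x_i+2g(\nabla\log f_0,\nabla x_i)=0$. The field $\nabla\log f_0=(2-k)\nabla\log\cosh d_0$ is bounded together with its derivative. The oscillation of $x_i$ on the metric unit ball about $q$ tends to zero as $|q|\to1$, and the interior Schauder estimate gives the claim.
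\end{proof}

We put $N=\tilde N/\Gamma$ and $N_{a,b}=\{a<r<b\}\subset N$. The preimage in $\tilde N$ of a set $W\subset N$ is denoted by $\tilde W$.

\section{Pluriharmonic functions on the collar}

The goal of this section is Proposition~\ref{singular}. A symmetric two-tensor is called \emph{exact} if it has the form $\cP u$ for a distribution $u$, and \emph{closed} if it is locally exact. In this section convexity of subsets of a chart is meant in the Euclidean sense.

Let $P_0$ be the column formed by a basis of the span of the operators $\Delta_L$. Regard its entries as elements of the polynomial ring $\cR=\mathbb C[\partial_1,\dots,\partial_m]$, and let $I$ be the ideal which they generate. The transpose of a free resolution of $\cR/I$ is a complex
\begin{equation}\label{complex}
\cR\xrightarrow{P_0}\cR^{b_1}\xrightarrow{P_1}\cR^{b_2}\xrightarrow{P_2}\cR^{b_3}.
\end{equation}
By Lemma~\ref{flatform}, $\cP(f_0F)=\Phi\,P_0F$ for a smooth injective bundle map $\Phi$. By \ref{app:const}(A), the closed tensors in a chart are the $\Phi\alpha$ with $P_1\alpha=0$. In particular, the square integrable closed tensors on any open set form a Hilbert space.

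\begin{lemma}\label{ext}
The complex \eqref{complex} is exact at $\cR^{b_2}$.
\end{lemma}

\begin{proof}
The cohomology in question is $\operatorname{Ext}^2(\cR/I,\cR)$. It vanishes if the zero set of $I$ has complex codimension at least three \cite[Chapter 18]{Eis}. Let $\xi+i\eta\ne0$ be a zero, with $\xi,\eta\in\R^m$. Since $\Delta_0\in I$, we have $|\xi|=|\eta|$ and $\xi\perp\eta$. The line through $0$ and $\xi$ gives $|p_\xi\eta|=|\xi|$, so $\eta\in L_\xi$. The zero set therefore has real dimension at most $m+k-2$, and complex codimension at least $kn/2+1\ge3$.
\end{proof}

\begin{lemma}\label{local}
Let $K\subset S$ be a compact set which is either convex or of the form $B\setminus\cC$, where $B=\{|q|\le\mu,\ x_1\ge-\delta\}$ and $\cC$ is a bounded open convex set with
\begin{equation}\label{cap}
\bar\cC\cap\{x_1\ge-\delta\}\subset\{|q|<\mu\}.
\end{equation}
Then every open neighbourhood $W$ of $K$ contains an open neighbourhood $W'$ of $K$ for which there is a bounded linear map assigning to each closed $\alpha\in L^2(W)$ a function $u\in H^2(W')$ with $\cP u=\alpha$ on $W'$.
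\end{lemma}

\begin{proof}
It suffices to solve $P_0F=\alpha$, for $\alpha\in L^2(W)^{b_1}$ with $P_1\alpha=0$, on a neighbourhood of $K$ which does not depend on $\alpha$. Indeed, $\Delta_0F$ is then locally in $L^2$, so $F\in H^2(W')$ on a slightly smaller neighbourhood. The solution of least norm depends linearly on $\alpha$, and boundedly by the closed graph theorem.

If $K$ is convex, we apply \ref{app:const}(A). In the second case $B\setminus W$ is a compact subset of $\cC$. Choose open convex sets $\cC_1\Subset\cC_2\Subset\cC$ containing it. For $\mu'>\mu$ and $\delta'>\delta$ close to $\mu$ and $\delta$, the set $B'=\{|q|<\mu',\ x_1>-\delta'\}$ lies in $W\cup\cC_1$, and \eqref{cap} holds with $\delta'$ in place of $\delta$. Fix $\delta''\in(\delta,\delta')$. Let $\chi$ be a smooth function which vanishes near $\bar\cC_1$, with $1-\chi$ compactly supported in $\cC_2$. Let $\theta=\theta(x_1)$ be equal to $1$ near $[-\delta'',\infty)$ and to $0$ near $(-\infty,-\delta']$.

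The product $\chi\alpha$ is defined on $B'$, and $\beta=\theta P_1(\chi\alpha)$ has compact support in $B'\cap\cC_2$. The support of $P_2\beta$ lies in the convex set $\cC_3=\cC_2\cap\{x_1<-\delta''\}$. By \ref{app:const}(C), $P_2\beta=P_2\beta'$ for some $\beta'$ with compact support in $\cC_3$. By Lemma~\ref{ext} and \ref{app:const}(B), $\beta-\beta'=P_1\alpha'$ for some $\alpha'$ with compact support in $\cC_2$. On the convex set $B''=B'\cap\{x_1>-\delta''\}$ we now have $P_1(\chi\alpha-\alpha')=0$, so $\chi\alpha-\alpha'=P_0F$ there. Thus $P_0F=\alpha$ on the neighbourhood $B''\setminus\bar\cC_2$ of $K$.
\end{proof}

For an open set $W\subset N$, let $\cZ(W)$ be the Hilbert space of closed tensors in $L^2(\tilde W)$. It is a unitary representation of $\Gamma$.

\begin{lemma}\label{finite}
Let $r_0<a<b$. If $a_1<a$ and $b_1>b$ are sufficiently close to $a$ and $b$, then there are an integer $l$ and a bounded equivariant linear map $\Theta:\cZ(N_{a_1,b_1})\to\ell^2(\Gamma)^l$ such that every element of $\ker\Theta$ is exact on $\tilde N_{a,b}$.
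\end{lemma}

\begin{proof}
Put $K_0=\{a\le r\le b\}\subset N$. At a point of $\partial K_0$ take a centred chart in which $\nabla r(0)$ points along the positive $x_1$-axis. The Christoffel symbols vanish at the origin, so $r$ has positive definite Euclidean Hessian on a small ball $\{|q|\le2\mu\}$, which we take disjoint from the other component of $\partial K_0$. If the point lies on $\{r=b\}$, put $B=\{|q|\le\mu\}$. If it lies on $\{r=a\}$, put $B=\{|q|\le\mu,\ x_1\ge-\delta\}$, with $\delta>0$ so small that \eqref{cap} holds for $\cC=\{|q|<2\mu,\ r<a\}$. This is possible because $\bar\cC$ meets $\{x_1\ge0\}$ only at $0$.

Choose finitely many of these sets $B_1,\dots,B_s$ and functions $0\le\phi_j\in C_c^\infty(\Int B_j)$ whose sum is positive on $\partial K_0$. Put
$$
K_j=\Big\{a-\eps\sum_{i\le j}\phi_i\le r\le b+\eps\sum_{i\le j}\phi_i\Big\}.
$$
For small $\eps>0$, each $K_{j-1}\cap B_j$ is a set of one of the two kinds in Lemma~\ref{local}. Moreover $K_0\subset\Int K_s$. We take any $a_1<a$ and $b_1>b$ with $N_{a_1,b_1}\subset K_s$, and write $\cZ=\cZ(N_{a_1,b_1})$.

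Let $W$ be a neighbourhood of $K_{j-1}$ and $\alpha\in\cZ(W)$. Applying Lemma~\ref{local} on each sheet, we obtain a neighbourhood $W'\subset W$ of $K_{j-1}\cap B_j$ and $u\in H^2(\tilde W')$ with $\cP u=\alpha$. Let $\chi\in C_c^\infty(\Int B_j)$ be equal to $1$ on an open set $O\supset\supp\phi_j$. The tensor $\alpha-\cP(\chi u)$ is defined over the neighbourhood $W''=W'\cup(W\setminus\supp\chi)$ of $K_{j-1}$, and it vanishes over $W''\cap O$. It extends by zero to an element of $\cZ(W''\cup O)$, and $W''\cup O\supset K_j$.

Starting with $\alpha\in\cZ$, after $s$ such steps we have a closed tensor $\alpha'$ over a neighbourhood of $K_s$. Cover $K_s$ by finitely many small balls over which $\alpha'=\cP u_i$ by Lemma~\ref{local}. With a subordinate partition of unity $\chi_i$, let $A\alpha$ be the restriction of $\alpha'-\cP(\sum\chi_iu_i)$ to $\tilde N_{a_1,b_1}$. Over the $j$-th ball it equals $\cP\sum_i\chi_i(u_j-u_i)$, and the pluriharmonic functions $u_j-u_i$ satisfy interior estimates of all orders. Every operation has been linear, bounded and the same on all sheets. Hence $A:\cZ\to\cZ$ is equivariant and bounded from $L^2$ to $H^1$, and $\alpha-A\alpha$ is exact on $\tilde N_{a,b}$.

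Cut $N_{a_1,b_1}$, up to a null set, into finitely many simply connected Lipschitz domains. On each of them the inclusion $H^1\to L^2$ is compact, so it is approximated in norm by its compositions with orthogonal projections of finite rank. Using these on all sheets, we get an equivariant orthogonal projection $\mathsf p$ of $L^2(\tilde N_{a_1,b_1})$, with range isomorphic to some $\ell^2(\Gamma)^l$, such that $\|(1-\mathsf p)A\|\le\frac12$. Let $\mathsf z$ be the orthogonal projection onto $\cZ$. Then $J=1-\mathsf z(1-\mathsf p)A$ is invertible on $\cZ$, and $1-A=J-\mathsf z\mathsf pA$. Put $\Theta=\mathsf pAJ^{-1}$. If $\Theta\alpha=0$, then $\alpha=(1-A)J^{-1}\alpha$, which is exact on $\tilde N_{a,b}$.
\end{proof}

\begin{prop}\label{singular}
Let $r_0<a<b$, and let $p\in\tilde N$ with $r(p)=b$. There is a pluriharmonic function $f$ on $\tilde N_{a,b}$ such that:

{\bf (I)} $f$ extends pluriharmonically across every point of $\{r=b\}$ outside the orbit $\Gamma p$.

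{\bf (II)} The functions $f$ and $f-f\circ\gamma$, $1\ne\gamma\in\Gamma$, are unbounded as $p$ is approached along the geodesic normal to $\{r=b\}$.
\end{prop}

\begin{proof}
Take a chart centred at $p$, on a ball with pairwise disjoint translates, in which $\nabla r(0)$ points along the positive $x_1$-axis. The hyperplane $\Pi$ is totally geodesic and tangent to $\{r=b\}$ at $p$, so $r>b$ on $\Pi\setminus\{p\}$ in this chart. Let $\chi$ be a cut-off function supported in the chart and equal to $1$ near $p$. Choose $b'>b$ such that $r>b'$ on $\Pi\cap\supp d\chi$. We apply Lemma~\ref{finite} to $a$ and some $b_0\in(b,b')$, taking $b_1<b'$.

By Lemma~\ref{flatform}, the functions
$$
f_j=f_0\,\partial_{x_1}^j|q_0|^{2-k},\qquad 1\le j\le l'=4l+1,
$$
are pluriharmonic off $\Pi$. On the negative $x_1$-axis they have poles of distinct orders at $0$, so every non-trivial linear combination is unbounded there. Within $\{r<b'\}$ the tensor $\cP(\chi f_j)$ vanishes near $\Pi$, and so it extends by zero to a smooth closed tensor $\alpha_j$. Define a bounded equivariant map
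$$
\Psi:\ell^2(\Gamma)^{l'}\to\cZ(N_{a_1,b_1}),\qquad \Psi c=\sum_{\gamma,j}c_j(\gamma)\,\gamma_*\alpha_j .
$$
Let $V$ be the partial isometry in the polar decomposition of $\Theta\Psi$. It is equivariant and $\ker V=\ker\Theta\Psi$. Denote by $e_j$ and $e_i'$ the standard basis vectors of $\ell^2(\Gamma)^{l'}$ and $\ell^2(\Gamma)^l$ supported at $1\in\Gamma$. Then
$$
\sum_j\|Ve_j\|^2=\sum_{i,j,\gamma}|\langle Ve_j,\gamma e_i'\rangle|^2=\sum_{i,j,\gamma}|\langle\gamma^{-1}e_j,V^*e_i'\rangle|^2=\sum_i\|V^*e_i'\|^2\le l .
$$
Hence $\|Ve_j\|<\frac12$ for some $j$. The vector $c=e_j-V^*Ve_j$ lies in $\ker\Theta\Psi$, and $|c_j(1)|>\frac12>|c_j(\gamma)|$ for all $\gamma\ne1$.

By Lemma~\ref{finite}, $\Psi c=\cP u$ on $\tilde N_{a,b_0}$, and $u$ is smooth by elliptic regularity. The function
$$
f=\sum_{\gamma,i}c_i(\gamma)\,(\chi f_i)\circ\gamma^{-1}-u
$$
is pluriharmonic on $\tilde N_{a,b_0}$ outside the translates of $\Pi\cap\supp\chi$. This gives (I). Near $p$ we have $f\circ\gamma=\sum_ic_i(\gamma)f_i-u\circ\gamma$, which gives (II).
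\end{proof}

\section{The envelope and the size of its boundary}

\subsection{The envelope}

Fix $r_0<a<b$ and let $\mathcal F$ be the set of all pluriharmonic functions on $\tilde N_{a,b}$. Consider families $(F_f)_{f\in\mathcal F}$ of pluriharmonic functions defined on one common open subset of $S$. Their germs form an \'etal\'e space over $S$, which is Hausdorff by analyticity. Let $\iota$ send $x\in\tilde N_{a,b}$ to the germ at $Dx$ of $(f\circ D_x^{-1})_{f}$, where $D_x^{-1}$ is the local inverse of $D$ through $x$. The connected component $X$ containing the image of $\iota$ is a domain over $S$, which we call the \emph{envelope}. Its projection is again denoted by $D$, and we put $R=R_X$. Continuing a section of $X$ is the same thing as continuing all members of the corresponding family.

The rule
$$
\gamma\cdot(F_f)_f=\big(F_{f\circ\gamma}\circ\rho(\gamma)^{-1}\big)_f
$$
defines an isometric action of $\Gamma$ on $X$, for which $\iota$ and $D$ are equivariant.

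Let $\Sigma=\{r=b\}\subset\tilde N$ and $\ell=\dist(\cdot,\Sigma)$. Choose $\eps>0$ such that $\{\ell<4\eps\}$ is a tubular neighbourhood of $\Sigma$ with cocompact closure in $\{r>a\}$. Put $U=\{r<b,\ \ell<2\eps\}$.

\begin{lemma}\label{embed}
The map $\iota$ is injective on $U$, and $R\circ\iota=\ell$ on $U$. In particular, $R$ is finite on $X$.
\end{lemma}

\begin{proof}
Let $x\in U$ and let $p_x\in\Sigma$ be the nearest point. The closed ball of radius $\ell(x)$ about $x$ is compact, is mapped isometrically onto a ball in $S$, and lies in $\tilde N_{a,b}\cup\{p_x\}$. By Proposition~\ref{singular}, some $f\in\mathcal F$ is unbounded on the radius ending at $p_x$. Hence $R(\iota x)=\ell(x)$, and $Dp_x$ is the only point of the boundary sphere near which some member of the family $\sigma_{\iota x}$ is unbounded.

Suppose that $\iota x=\iota y$ with $x,y\in U$. Then $\ell(x)=\ell(y)$ and $Dp_x=Dp_y$, and each $f\in\mathcal F$ takes the same values along the two radii. Proposition~\ref{singular} for $p=p_x$ shows that $p_y\in\Gamma p_x$, so $y=\gamma x$ for some $\gamma$. The same argument applies to all nearby pairs $x',y'$ with $\iota x'=\iota y'$, and it gives the same $\gamma$, since $\Gamma$ acts on $\tilde N$ by deck transformations. Thus $f\circ\gamma=f$ near $x$, and hence on $\tilde N_{a,b}$, for all $f\in\mathcal F$. By Proposition~\ref{singular}(II), $\gamma=1$.
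\end{proof}

We now put the rest of the collar back. Let $Y$ be obtained by gluing $X$ and $\tilde N'=U\cup\{r\ge b\}$ along $U$ by means of $\iota$. If $x_i\in U$ converges to $x\in\tilde N'$ and $\iota x_i$ converges to $z\in X$, then $\ell(x)=R(z)>0$, so $x\in U$ and $z=\iota x$. Hence $Y$ is Hausdorff, and it is a domain over $S$ with an isometric action of $\Gamma$. Some ball in $\tilde N'$ has pairwise disjoint translates, so $\Gamma$ is a discrete subgroup of the isometry group of $Y$. The isometry group of a connected Riemannian manifold acts properly \cite[Chapter I, \S4]{KN}. Therefore $\Gamma$ acts properly discontinuously, and $Y/\Gamma$ is an orbifold.

Fix $c<b$ such that $\ell<\eps$ on $\{c\le r\le b\}$, and put
$$
E=\{r\ge c\}\subset\tilde N',\qquad Y_0=Y\setminus\Int E\subset X .
$$
Since $\nabla\log r$ is bounded, closed balls of radius less than $\eps$ about points of $E$ are compact subsets of $\tilde N'$. Consequently,
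\begin{equation}\label{end}
R_Y\ge\eps\ \text{ on }E,\qquad E\text{ is closed in }Y.
\end{equation}
Thus $Y_0$ is a manifold with boundary $\{r=c\}$, and it is closed in $X$.

\subsection{Pseudoconvexity}

\begin{lemma}\label{hartogs}
Let $\psi$ be smooth near $0\in S$, with $\psi(0)=0$ and gradient $\nu\ne0$ at $0$. Suppose that $\Delta_L\psi(0)>0$ for a line $L\subset\ker d\psi(0)$. Then there is a ball $B$ about $0$ such that, for small $s>0$, every pluriharmonic function on $\{\psi>0\}$ agrees near $s\nu$ with a pluriharmonic function on $B$.
\end{lemma}

\begin{proof}
Put $\psi_1=\psi-\delta|q|^2$. For small $\delta,\mu>0$ and every $|q|\le\mu$, we have $d\psi_1(q)\neq0$ and there is a line $L_q\subset\ker d\psi_1(q)$ with $\Delta_{L_q}\psi_1(q)>0$. Indeed, we may rotate $L$ by an element of the stabilizer of $0$ close to the identity. The set $K=\{\psi_1\ge0,\ |q|=\mu\}$ is compact in $\{\psi>0\}$.

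Let $f_0F$ be real and pluriharmonic on $\{\psi>0\}$. For $t,t'>0$ consider the maximum of $F_1=F+t'|q|^2$ on $\{\psi_1\ge t,\ |q|\le\mu\}$, and suppose that it is attained at a point with $|q|<\mu$. By the Lagrange conditions there is $\lambda\ge0$ such that the Euclidean Hessian of $F_1+\lambda\psi_1$ at $q$ is negative semidefinite on $\ker d\psi_1(q)$. But its trace over $L_q$ is positive. So the maximum is attained on $K$. Letting $t,t'\to0$, we get $F\le\max_KF$ on $\{\psi_1>0,\ |q|\le\mu\}$.

By Lemma~\ref{flatform}, this also applies to $\pm\partial^\beta F$ for every multi-index $\beta$. Since $\Delta_0F=0$ on a fixed neighbourhood of $K$, we obtain
$$
|\partial^\beta F(s\nu)|\le\max_K|\partial^\beta F|\le C_F\,C^{|\beta|}\,|\beta|!
$$
for small $s>0$, with $C$ independent of $F$ and $s$. The Taylor series at $s\nu$ thus converges on a ball of fixed radius, and its sum is annihilated by all $\Delta_L$.
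\end{proof}

\begin{lemma}\label{psh}
The function $w=\sinh^{2-k}R$ is plurisubharmonic on $X$.
\end{lemma}

\begin{proof}
Let $x\in X$, identify a neighbourhood of $x$ with its image in $S$, and let $B_y\subset S$ be the ball of radius $R(y)$ about $y$. There is a point $z\in\partial B_x$ across which $\sigma_x$ cannot be continued. Otherwise the continuations to small balls centred on $\partial B_x$ would agree on their intersections, which are convex and meet $B_x$ when non-empty, and $\sigma_x$ would extend to a larger ball. For $y$ near $x$, the sections $\sigma_y$ agree at $x$. They therefore define one section over the union $O$ of the balls $B_y$. In particular $z\notin O$, that is, $R(y)\le\dist(y,z)$.

After applying an element of $G$, we may assume that $z=0$ and that $x$ lies on the positive $x_1$-axis. A test function for $w$ at $x$ has the form $\sinh^{2-k}\phi$, with $\phi\le R$ and $\phi(x)=R(x)$. Both $\phi$ and $h=\dist(\cdot,\Pi)$ touch $\dist(\cdot,0)$ from below at $x$, so these three functions have the same $1$-jet there. Since $\sinh^{2-k}h$ is pluriharmonic and $\sinh^{2-k}$ is decreasing, it suffices to prove that
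\begin{equation}\label{compare}
\tr_{T_xL}\nabla^2(\phi-h)(x)\le0
\end{equation}
for every line $L$ through $x$. As $x$ is a critical point of $\phi-h$, the left-hand side is a positive multiple of $\Delta_L(\phi-h)(x)$.

If $L=\{q'=0\}$, then $h=\dist(\cdot,0)\ge\phi$ on $L$, and \eqref{compare} follows. Otherwise $q\mapsto(0,q')$ is a similarity of $L$ onto a line $L'\subset\{q_0=0\}$ through $0$. Let $y:\R^m\to L$ be an affine map which inverts it on $L'$, and put
$$
\psi(q)=\phi(y(q))-\dist(y(q),q)
$$
for $q$ near $0$. Then $\psi(0)=0$ and $\{\psi>0\}\subset O$. Since $\phi-\dist(\cdot,0)$ is critical at $x$, the gradient of $\psi$ at $0$ is that of $-\dist(x,\cdot)$. It points along the positive $x_1$-axis, so $L'\subset\ker d\psi(0)$. By \ref{conv}(c), $\psi=(\phi-h)\circ y$ on $L'$. If \eqref{compare} failed, we would have $\Delta_{L'}\psi(0)>0$. Lemma~\ref{hartogs} would then continue all members of the family $\sigma_x$ to one ball about $z$, contrary to the choice of $z$.
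\end{proof}

\subsection{The capacity estimate}

\begin{prop}\label{capacity}
There is a constant $C$ such that for every small $t>0$ there is a $\Gamma$-invariant Lipschitz function $u_t:Y\to[0,1]$ with the following properties.

{\bf (I)} $u_t=0$ on $E$, and $u_t=1$ on $Y_0$ outside a cocompact subset of $\{R\ge t\}$.

{\bf (II)} $\displaystyle\int_{Y/\Gamma}|\nabla u_t|^2\le C\,t^{k-2}$.
\end{prop}

\begin{proof}
Fix a cocompact neighbourhood $K_0$ of $\{r=c\}$ in $Y_0$, and put $s_0=\max_{K_0}w+3$. Let $t<1$ be so small that $s_1=\sinh^{2-k}t>s_0$.

We first replace $w$ by a smooth function with cocompact sublevel sets. The metric $\min(R,1)^{-2}g$ on $X$ is complete, because $R$ is bounded away from zero along its Cauchy sequences. Let $\tau_0$ be the distance from a $\Gamma$-orbit in this metric. Its sublevel sets are cocompact, and it is locally $8/t$-Lipschitz for $g$ on $\{R>t/8\}$. On $\{R>t/4\}$ let $\tau(x)$ be the average of $\tau_0$ over the ball of radius $t/8$ about $x$, against a fixed smooth radial kernel. Then $\tau$ is smooth and invariant, $|\tau-\tau_0|\le1$, and $\nabla^2\tau$ is bounded. Since $\cP1>0$, we can add a positive constant to $\tau$ so that $\cP\tau\ge0$.

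Choose $\delta>0$ with $\delta\tau\le1$ on $K_0$. The function $w_1=w+\delta\tau$ is plurisubharmonic, and
$$
K=\{x\in Y_0:\ R(x)\ge t/2,\ w_1(x)\le s_1+1\}
$$
is cocompact. By Lemma~\ref{richberg} there is a smooth invariant function $v$ near $K$ with $\cP v\ge0$ and $w_1\le v\le w_1+1$. For $s_0\le s\le s_1$ put $V_s=K\cap\{v\le s\}$. On $V_s$ we have $R\ge t$ and $w_1\le s_1$. So $V_s$ lies in the interior of $K$ relative to $Y_0$. Also $K_0\subset K$, and $v<s_0$ on $K_0$.

Let $\capa(s)$ be the infimum of $\int_{Y/\Gamma}|\nabla u|^2$ over the invariant Lipschitz functions $u:Y\to[0,1]$ which are equal to $0$ on $E$ and to $1$ on $Y_0\setminus V_s$. This is a non-increasing function of $s$. A fixed cut-off function in $K_0$ shows that $\capa(s_0)\le C_0$, with $C_0$ independent of $t$. It suffices to prove that $\capa(s_1)\le C_0s_0/s_1$, and we may assume that $\capa(s_1)>0$.

Let $s$ be a regular value of $v$. Then $V_s/\Gamma$ is a compact orbifold whose boundary consists of $\{r=c\}$ and $\{v=s\}$. All integrals below are taken in this quotient. The infimum is attained by the harmonic function $u$ with boundary values $0$ and $1$ on these two parts. Green's formula and Hadamard's variational formula give
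\begin{equation}\label{hadamard}
\capa(s)=\int_{v=s}|\nabla u|,\qquad \capa'(s)=-\int_{v=s}\frac{|\nabla u|^2}{|\nabla v|}.
\end{equation}
Let $\nu$ be the outer unit normal of $V_s$. Since $\Delta u=0$, \eqref{divineq} yields
\begin{equation}\label{flux}
\int_{r=c}T_u(\nabla u,\nu)+\int_{v=s}T_u(\nabla u,\nu)\le0 .
\end{equation}
We evaluate both terms by \eqref{traces}. The space $H_\nu$ is tangent to the boundary. If two functions are constant on a hypersurface, their Hessians on its tangent space are proportional, with the same factor as their gradients. On $\{r=c\}$ we have $u=0$ and $\nabla u=-|\nabla u|\nu$, so
$$
T_u(\nabla u,\nu)=\frac{|\nabla u|^2}{|\nabla r|}\tr_{H_\nu}\nabla^2r\ge0 .
$$
On $\{v=s\}$ we have $u=1$ and $\nabla u=|\nabla u|\nu$. Moreover $\tr_{H_\nu}\nabla^2v\ge-n\kappa s$, because $\cP v\ge0$. Thus
$$
T_u(\nabla u,\nu)=\frac{|\nabla u|^2}{|\nabla v|}\tr_{H_\nu}\nabla^2v+n\kappa|\nabla u|\ge n\kappa\Big(|\nabla u|-s\frac{|\nabla u|^2}{|\nabla v|}\Big).
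$$
As $\kappa>0$, \eqref{hadamard} and \eqref{flux} give
$$
\capa(s)+s\capa'(s)\le0 .
$$
By Sard's theorem, the non-increasing function $\log\capa(s)$ has derivative at most $-1/s$ almost everywhere. Hence $\capa(s_1)\le\capa(s_0)\,s_0/s_1$.
\end{proof}

\section{Solution to the global equivalence problem}

We first deduce from Proposition~\ref{capacity} that $Y$ has only one sheet, and then that $Y_0/\Gamma$ has finite volume. The terminology for discrete groups is recalled in \ref{app:groups}, and $\mathcal H^j$ denotes Hausdorff measure.

\begin{lemma}\label{schlicht}
The map $D:Y\to S$ is injective, and its image has full measure.
\end{lemma}

\begin{proof}
Let $B\subset E$ be a ball with pairwise disjoint translates. For a unit vector $\xi$ let $c_\xi$ be the maximal geodesic of $Y$ with initial velocity $\xi$. For $x\in B$ and an integer $j\ge1$, let $A_{x,j}$ be the set of unit vectors $\xi$ at $x$ for which $c_\xi$ is not defined on all of $[0,j]$. Let $A_{x,j}^\delta$ be its $\delta$-neighbourhood in the unit sphere.

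There is a constant $C_j$ such that two geodesics of $S$ which leave a point at an angle less than $\delta$ remain at distance less than $t=C_j\delta$ up to time $j$. Suppose that $R_Y\ge t$ along $c_\xi$ for as long as it is defined within $[0,j]$. Then $c_\xi$ is defined on all of $[0,j]$, and the sections $\sigma_{c_\xi(s)}$ lift all these neighbouring geodesics. So $\xi\notin A_{x,j}^\delta$. In other words, if $\xi\in A_{x,j}^\delta$, then $c_\xi$ meets $\{R_Y<t\}$ by time $j$. For small $t$ we have $u_t=1$ on that set, by \eqref{end}, the inequality $R\le R_Y$ on $X$, and Proposition~\ref{capacity}(I). Since $u_t(x)=0$,
$$
1\le j\int_0^j|\nabla u_t|^2(c_\xi(s))\,ds\qquad\text{for }\xi\in A_{x,j}^\delta,
$$
where the integrand is taken to be zero when $c_\xi(s)$ is undefined.

We integrate over the unit tangent bundle of $B$. For each $s$, the geodesic flow preserves the Liouville measure and maps the part of this bundle on which it is defined onto a set with pairwise disjoint translates. Therefore
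$$
\int_B\vol(A_{x,j}^\delta)\,dx\le j^2\vol(S^{m-1})\int_{Y/\Gamma}|\nabla u_t|^2=O(\delta^{k-2}).
$$
Since $k-2>1$, Fatou's lemma gives a point $x\in B$ with $\liminf_{\delta\to0}\delta^{-1}\vol(A_{x,j}^\delta)=0$ for all $j$. A maximal $\delta$-separated subset of $A_{x,j}$ has $O(\delta^{1-m}\vol(A_{x,j}^\delta))$ elements. Hence $\mathcal H^{m-2}(A_{x,j})=0$ for all $j$.

The map $\sigma=\exp_x\circ\exp_{Dx}^{-1}$ is a section of $D$ over an open set $O\subset S$. The complement of $O$ lies in the cone over $\bigcup_jA_{x,j}$, so $\mathcal H^{m-1}(S\setminus O)=0$. A closed set with this property does not disconnect any ball. Let $y$ be in the closure of $\sigma(O)$, and let $B'$ be a small ball about $Dy$. The sections $\sigma$ and $\sigma_y$ agree at some point of the connected dense subset $O\cap B'$ of $B'$, and therefore on all of it. It follows that the closure of $\sigma(O)$ is open, so it is all of $Y$. It also follows that $y$ is the limit of $\sigma(q)$ as $q\to Dy$ in $O$. Thus $y$ is determined by $Dy$.
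\end{proof}

From now on we regard $Y$ as a subset of $S$. The group $\Gamma$ acts freely and properly discontinuously on the open set $\Int E$. So $\rho$ is injective with discrete image, and we identify $\Gamma$ with $\rho(\Gamma)$. By \eqref{end}, $E$ is closed in $S$.

\begin{lemma}\label{core}
The set $\cC=S\setminus\Int E$ is geodesically convex, and $\cC/\Gamma$ has finite volume.
\end{lemma}

\begin{proof}
The boundary of $\cC$ is $\{r=c\}\cong\tilde M$. It is connected, and so $\cC$ is connected. Near its boundary $\cC$ is given by $r\le c$, so it is locally convex. A closed, connected and locally convex subset of a Hadamard manifold is convex.

For a smooth compactly supported function $u$ on $S/\Gamma$, integration of \eqref{divineq} gives $n\kappa\|\nabla u\|^2\le\|\Delta u\|^2$. The Laplacian of a complete orbifold is essentially self-adjoint, so the spectrum of $-\Delta$ lies in $\{0\}\cup[n\kappa,\infty)$. If $0$ belonged to it, it would be an eigenvalue with a constant eigenfunction. This is impossible, because $E/\Gamma$ has infinite volume. We have recovered Corlette's inequality
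\begin{equation}\label{gap}
n\kappa\int_{S/\Gamma}u^2\le\int_{S/\Gamma}|\nabla u|^2 .
\end{equation}
Let $\chi$ be an invariant cut-off function which equals $1$ on $\cC$ and vanishes where $r\ge c+1$. The functions $\chi(1-u_t)$ have compact support in $Y/\Gamma$ and bounded energy. Since $Y$ is connected and $u_t=0$ on $E$, the Poincar\'e inequality and Proposition~\ref{capacity}(II) show that $u_t\to0$ in $L^2_{\rm loc}(Y)$. By \eqref{gap} and Fatou's lemma, $Y_0/\Gamma$ has finite volume. Finally, $\cC\setminus Y_0=S\setminus Y$ is a null set.
\end{proof}

\begin{thrm}\label{main}
Let $M$ be a closed connected manifold with a flat qc structure of dimension $4n+3\ge7$, or with an octonionic contact structure. Let $G=PSp(n+1,1)$ or $G=F_{4(-20)}$, respectively.

{\bf (I)} The holonomy maps $\pi_1(M)$ isomorphically onto a discrete subgroup $\Gamma\subset G$, and the developing map is a diffeomorphism of $\tilde M$ onto the domain of discontinuity $\Omega(\Gamma)$. Thus $M=\Omega(\Gamma)/\Gamma$ is the entire boundary at infinity of the complete orbifold $S/\Gamma$.

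{\bf (II)} The group $\Gamma$ is geometrically finite, and all its cusps have maximal rank.

{\bf (III)} Two such manifolds are equivalent if and only if their holonomy groups are conjugate in $G$. Every geometrically finite subgroup of $G$ which has only cusps of maximal rank and acts freely on a non-empty domain of discontinuity occurs as a holonomy group.
\end{thrm}

\begin{proof}
We have seen that $\rho$ is injective with discrete image. The local diffeomorphism $D$ of Lemma~\ref{collar} is injective on $\tilde M\times[c,\infty)$ by Lemma~\ref{schlicht}. It is therefore injective on $\tilde M\times[c,\infty]$, since two boundary points with the same image would have disjoint neighbourhoods whose images overlap in $S$. So $\dev$ is injective.

The group $\Gamma$ acts properly discontinuously on the open subset $D(\tilde M\times(c,\infty])$ of $\bar S$. Hence $\Omega_0=\dev(\tilde M)$ lies in $\Omega(\Gamma)$. The set $(E\cup\Omega_0)/\Gamma\cong M\times[c,\infty]$ is compact, and so it is closed in the Hausdorff space $(S\cup\Omega(\Gamma))/\Gamma$. Its complement is open and has finite volume by Lemma~\ref{core}. But every neighbourhood of a point of $\Omega(\Gamma)/\Gamma$ has infinite volume. Thus $\Omega_0=\Omega(\Gamma)$, which proves (I).

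The non-empty closed convex invariant set $\cC$ contains the convex hull of the limit set. Its $1$-neighbourhood has finite volume modulo $\Gamma$, by Lemma~\ref{core} and because $\partial\cC$ is cocompact. The group $\Gamma$ is finitely generated and linear, so its finite subgroups have bounded order by Selberg's lemma. By \ref{app:groups}, $\Gamma$ is geometrically finite. Its cusps have maximal rank because $\Omega(\Gamma)/\Gamma$ is compact. This proves (II).

Equivalent manifolds have conjugate holonomy groups, and the converse follows from (I). Let $\Gamma$ be a group as in (III). Let $\Omega_1$ be a component of $\Omega(\Gamma)$ and $\Gamma_1$ its stabilizer. By \ref{app:groups}, $\Omega_1/\Gamma_1$ is a closed flat manifold. Its holonomy group is $\Gamma_1$ and its developing image is $\Omega_1$. By (I), $\Omega_1=\Omega(\Gamma_1)\supset\Omega(\Gamma)$. Hence $\Omega_1=\Omega(\Gamma)$ and $\Gamma_1=\Gamma$.
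\end{proof}

\begin{cor}
Let $\Gamma$ be a convex cocompact subgroup of $PSp(n+1,1)$, $n\ge1$, or of $F_{4(-20)}$, and suppose that $\Gamma$ is not a lattice. Then $\Omega(\Gamma)$ is connected and simply connected.
\end{cor}

\begin{proof}
A torsion-free subgroup of finite index has the same domain of discontinuity and acts freely on it. By Theorem~\ref{main}, this domain is the universal covering of a closed flat manifold.
\end{proof}

The connectedness is a known consequence of Corlette's bound on the dimension of the limit set \cite{Cor1}. The conclusion of the next corollary was obtained by Baues and Kamishima \cite{BK} for closed aspherical qc manifolds, flat or not, under the assumption that the Reeb fields generate a group of automorphisms.

\begin{cor}
A closed aspherical flat qc manifold, or a closed aspherical octonionic contact manifold, is equivalent to a Heisenberg infra-nilmanifold $(\partial S\setminus\{p\})/\Gamma$.
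\end{cor}

\begin{proof}
The group $\Gamma=\pi_1(M)$ is torsion-free. If it has no cusps, then $M$ is the boundary of the compact aspherical manifold $(S\cup\Omega(\Gamma))/\Gamma$, and the inclusion is a homotopy equivalence by Theorem~\ref{main}(I). This is impossible, since the inclusion annihilates the fundamental class modulo two. So there is a parabolic fixed point $p$, and $(\partial S\setminus\{p\})/\Gamma_p$ is a closed aspherical manifold. Its open subset $\Omega(\Gamma)/\Gamma_p$ is aspherical with the same fundamental group. This subset therefore has non-zero top homology modulo two, and so it is compact. It follows that $\Omega(\Gamma)=\partial S\setminus\{p\}$ and $\Gamma=\Gamma_p$.
\end{proof}

\section{Appendix}

Here we state the general results quoted above and supply the smoothing lemma.

\subsection{Systems with constant coefficients}\label{app:const}

Let $U\subset\R^m$ be open and convex. Let $\mathcal D'(U)$ and $\mathcal E'(U)$ be the spaces of distributions and of compactly supported distributions, and let $\cR^a\xrightarrow{P}\cR^b\xrightarrow{P'}\cR^c$ be a complex of polynomial matrices. The following theorems are due to Ehrenpreis, Malgrange and Palamodov, see \cite{Mal,Pal} and \cite[\S7.6]{Hor}.

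(A) If the transposed complex is exact, then $\mathcal D'(U)^a\to\mathcal D'(U)^b\to\mathcal D'(U)^c$ is exact.

(B) If the complex itself is exact, then $\mathcal E'(U)^a\to\mathcal E'(U)^b\to\mathcal E'(U)^c$ is exact.

(C) If $\beta\in\mathcal E'(\R^m)^a$ and $P\beta$ is supported in $U$, then $P\beta=P\beta'$ for some $\beta'\in\mathcal E'(U)^a$.

Statements (A) and (B) say that $\mathcal D'(U)$ is an injective and $\mathcal E'(U)$ a flat $\cR$-module. Statement (C) is the division theorem with bounds for entire functions, combined with the Paley--Wiener--Schwartz theorem.

\subsection{Smoothing}

The following is Richberg's argument \cite{Ric}, with attention to the group action and to the term of order zero in $\cP$.

\begin{lemma}\label{richberg}
Let $w$ be an invariant plurisubharmonic function on an invariant open subset of $Y$, and let $K$ be a cocompact subset of this set. Then there is a smooth invariant function $v$ near $K$ with $\cP v\ge0$ and $w\le v\le w+1$.
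\end{lemma}

\begin{proof}
Take a chart centred at a point of $K$, so that the finite stabilizer of the point acts linearly. By Lemma~\ref{flatform}, $F=w/f_0$ satisfies $(\Delta_L+\delta\Delta_0)F\ge0$ in the viscosity sense for all $L$ and all $\delta>0$. After a linear change of variables this says that $F$ is subharmonic, so the inequality holds for distributions. Hence $\Delta_LF\ge0$ for all $L$. Radial mollification of $F$ now gives smooth plurisubharmonic functions, invariant under the stabilizer, which converge to $w$ locally uniformly.

Choose finitely many orbits of such balls $B_i$, with cut-off functions $0\le\theta_i\le1$ supported in them, so that the interiors of the sets $\{\theta_i=1\}$ cover $K$. All choices are made equivariantly. Choose $C\ge1$ with $\cP(\theta_i+C)\ge0$, put $\delta=1/(C+2)$, and take smooth plurisubharmonic $w_i$ on $B_i$ with $|w_i-w|<\delta/8$. Put $v_i=w_i+\delta(\theta_i+C)$.

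Let $\mathsf M$ be the convolution of the maximum function, in each variable, with a smooth even probability density supported in $[-\delta/8,\delta/8]$. Let $v(x)$ be the value of $\mathsf M$ on those $v_i(x)$ for which $x\in B_i$. At points close to $K$ where $\theta_i=0$, some $v_j$ exceeds $v_i$ by more than $\delta/2$, and $v_i$ does not contribute. So $v$ is smooth near $K$, and $w\le v\le w+1$. The function $\mathsf M$ is convex and non-decreasing, with $\sum\partial_i\mathsf M=1$ and $\mathsf M\ge\max$. By \eqref{traces},
$$
\cP v\ge\sum_i\partial_i\mathsf M\;\cP v_i+\kappa\Big(v-\sum_i\partial_i\mathsf M\;v_i\Big)g\ge0.
$$
\end{proof}

\subsection{Geometrically finite groups}\label{app:groups}

The reference here is Bowditch \cite{Bow}. For a discrete subgroup $\Gamma\subset G$, the limit set is the set of accumulation points in $\partial S$ of an orbit in $S$. Its complement in $\partial S$ is the domain of discontinuity $\Omega(\Gamma)$, and $\Gamma$ acts properly discontinuously on $S\cup\Omega(\Gamma)$.

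The group is \emph{geometrically finite} if $(S\cup\Omega(\Gamma))/\Gamma$ is the union of a compact set and finitely many closed cusp regions. Each cusp region is identified with the complement of a relatively compact open set in $(\bar S\setminus\{p\})/\Gamma_p$, where $\Gamma_p$ is the stabilizer of a parabolic fixed point $p$. The group is \emph{convex cocompact} if there are no cusps. A cusp has \emph{maximal rank} if $\Gamma_p$ acts cocompactly on the Heisenberg group $\partial S\setminus\{p\}$. Thus, for a geometrically finite group, $\Omega(\Gamma)/\Gamma$ is compact if and only if all cusps have maximal rank.

Bowditch proves that $\Gamma$ is geometrically finite if and only if its finite subgroups have bounded order and some uniform neighbourhood of the convex hull of the limit set has finite volume modulo $\Gamma$. He also proves that such groups are finitely generated.

\begin{thebibliography}{MSY}

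\bibitem[Al1]{Al1} S. Alesker, \emph{Pluripotential theory on quaternionic manifolds}, J. Geom. Phys. 62 (2012), 1189--1206.

\bibitem[Al2]{Al2} S. Alesker, \emph{Plurisubharmonic functions on the octonionic plane and $Spin(9)$-invariant valuations on convex sets}, J. Geom. Anal. 18 (2008), 651--686.

\bibitem[Ale]{Ale} R. Alexandre, \emph{Geodesic convexity and closed nilpotent similarity manifolds}, arXiv:2003.03169.

\bibitem[AG]{AG} A. Andreotti, H. Grauert, \emph{Th\'eor\`emes de finitude pour la cohomologie des espaces complexes}, Bull. Soc. Math. France 90 (1962), 193--259.

\bibitem[Bas]{Bas} R. J. Baston, \emph{Quaternionic complexes}, J. Geom. Phys. 8 (1992), 29--52.

\bibitem[BK]{BK} O. Baues, Y. Kamishima, \emph{On the automorphism group of parabolic structures and closed aspherical manifolds}, arXiv:2309.13569.

\bibitem[Bi1]{Biq1} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

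\bibitem[Bi2]{Biq2} O. Biquard, \emph{M\'etriques autoduales sur la boule}, Invent. Math. 148 (2002), 545--607.

\bibitem[Bow]{Bow} B. H. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995), 229--274.

\bibitem[BS]{BS} D. Burns, S. Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. 33 (1976), 223--246.

\bibitem[CS]{CS} A. \v Cap, J. Slov\'ak, \emph{Parabolic Geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[CCY]{CCY} J.-H. Cheng, H.-L. Chiu, P. Yang, \emph{Uniformization of spherical CR manifolds}, Adv. Math. 255 (2014), 182--216.

\bibitem[Co1]{Cor1} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990), 521--541.

\bibitem[Co2]{Cor2} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992), 165--182.

\bibitem[Eis]{Eis} D. Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

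\bibitem[Gra]{Gra} H. Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. 68 (1958), 460--472.

\bibitem[GHS]{GHS} M. Gromov, G. Henkin, M. Shubin, \emph{Holomorphic $L^2$ functions on coverings of pseudoconvex manifolds}, Geom. Funct. Anal. 8 (1998), 552--585.

\bibitem[H\"or]{Hor} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem[IV]{IV} S. Ivanov, D. Vassilev, \emph{Conformal quaternionic contact curvature and the local sphere theorem}, J. Math. Pures Appl. 93 (2010), 277--307.

\bibitem[Kam]{Kam} Y. Kamishima, \emph{Geometric superrigidity of $(4n+3)$-manifolds with quaternionic hyperbolic fundamental groups}, RIMS K\^oky\^uroku 1022.

\bibitem[KN]{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of Differential Geometry I}, Interscience, 1963.

\bibitem[KLZ]{KLZ} S. Kong, P. Li, D. Zhou, \emph{Spectrum of the Laplacian on quaternionic K\"ahler manifolds}, J. Differential Geom. 78 (2008), 295--332.

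\bibitem[Kui]{Kui} N. H. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. 50 (1949), 916--924.

\bibitem[Mal]{Mal} B. Malgrange, \emph{Syst\`emes diff\'erentiels \`a coefficients constants}, S\'eminaire Bourbaki, Exp. 246 (1962/63).

\bibitem[MS]{MS} I. Minchev, J. Slov\'ak, \emph{On the equivalence of quaternionic contact structures}, Ann. Global Anal. Geom. 53 (2018), 331--375.

\bibitem[MSY]{MSY} N. Mok, Y.-T. Siu, S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. 113 (1993), 57--83.

\bibitem[Mos]{Mos} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Stud. 78, Princeton Univ. Press, 1973.

\bibitem[NR]{NR} T. Napier, M. Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998), 375--396.

\bibitem[Pal]{Pal} V. P. Palamodov, \emph{Linear Differential Operators with Constant Coefficients}, Springer, 1970.

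\bibitem[Ric]{Ric} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.

\bibitem[Sal]{Sal} H. Salzmann, D. Betten, T. Grundh\"ofer, H. H\"ahl, R. L\"owen, M. Stroppel, \emph{Compact Projective Planes}, de Gruyter, 1995.

\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar curvature}, Invent. Math. 92 (1988), 47--71.

\bibitem[SW1]{SW1} Y. Shi, W. Wang, \emph{On conformal qc geometry, spherical qc manifolds and convex cocompact subgroups of $Sp(n+1,1)$}, arXiv:1509.05961.

\bibitem[SW2]{SW2} Y. Shi, W. Wang, \emph{The Yamabe operator and invariants on octonionic contact manifolds and convex cocompact subgroups of $F_{4(-20)}$}, arXiv:2103.01477.

\bibitem[Yam]{Yam} K. Yamaguchi, \emph{Differential systems associated with simple graded Lie algebras}, Adv. Stud. Pure Math. 22 (1993), 413--494.

\end{thebibliography}

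\end{document}
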